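\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Core}{\mathrm{Core}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\smallsetminus}

\counterwithin{equation}{subsection}
\counterwithout{subsection}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
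\newtheorem{intro-theorem}{Theorem}
\expandafter\renewcommand\csname theintro-theorem\endcsname{\Alph{intro-theorem}}
\newtheorem{intro-corollary}[intro-theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title[Arbitrary degenerations of Calabi-Yau type hypersurfaces]{Arbitrary degenerations of Calabi-Yau type hypersurfaces and a higher canonical bundle formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_t$ be a one-parameter degeneration of smooth hypersurfaces of degree $d\ge 3$ in $\P^n$, where $n+1=(m+1)d$. We prove that the growth of the Hodge norm of $\mathrm{Res}(\Omega/f_t^{m+1})$ is given exactly by the greatest root of a local Bernstein-Sato polynomial and its multiplicity. We also compute the core of the limit mixed Hodge structure from a simple Hodge module on the special fiber. Nothing is assumed about the singularities, so this extends Park's results from $m$-Du Bois limits to all limits.

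We deduce that, in every dimension and every degree $d\ge3$, the number $\max\{0,\frac{n+1}{d}-\wt\alpha(X)\}$ is the Lelong number at $X$ of a Hodge metric, where $\wt\alpha$ is the minimal exponent. For families of Calabi-Yau type hypersurfaces we prove a canonical bundle formula with inversion of adjunction: the total space is $m$-Du Bois (resp. $m$-rational) if and only if the induced generalized pair on the base is lc (resp. klt).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge 3$ and $n+1=(m+1)d$. A smooth hypersurface $\{f=0\}\subset\P^n$ of degree $d$ is then of \emph{Calabi-Yau type}. By Griffiths \cite{Gri69}, the deepest nonzero step of the Hodge filtration on its middle cohomology is the line spanned by
$$
\omega_f:=\mathrm{Res}\,\frac{\Omega}{f^{m+1}},\qquad \Omega:=\sum_{i=0}^n(-1)^ix_i\,dx_0\wedge\cdots\wedge\widehat{dx_i}\wedge\cdots\wedge dx_n .
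$$
Park \cite{Park25} showed that, when the hypersurface degenerates to one with $m$-Du Bois singularities, the limit of this line is governed by local invariants of the singularities. He also conjectured that the line polarizes a Baily-Borel compactification of the moduli space, in the sense of Bakker-Filipazzi-Mauri-Tsimerman \cite{BFMT25}.

GIT polystable limits need not be $m$-Du Bois, as one already sees for cubic fourfolds. These worse limits are where the Hodge bundle departs from the GIT polarization, so any Hodge-theoretic compactification has to account for them. This paper gives a local description that is valid for all limits.

We work with algebraic varieties over $\C$. Hypersurfaces are allowed to be reducible or non-reduced. Except in Theorem \ref{thm:lelong} and Corollary \ref{cor:defect}, we assume that $n+1=(m+1)d$.

\smallskip
\noindent
{\bf Limit Hodge structures via Bernstein-Sato polynomials.}
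Fix a smooth pointed curve $(C,0)$ with a local parameter $t$. A \emph{degeneration} is a divisor $\X=\{f=0\}\subset\P^n\times C$, where $f=f_t(x)$ has degree $d$ in $x$ and defines a smooth hypersurface for $t\ne0$. We write $\omega_t:=\omega_{f_t}$, and $\|\omega_t\|^2=|\int\omega_t\wedge\overline{\omega_t}|$ for its Hodge norm. The behavior of $\omega_t$ as $t\to0$ was known in the following cases.

\begin{itemize}
\item $m=0$: the growth of $\|\omega_t\|$ is given by a log canonical threshold and the dimension of a dual complex \cite{BJ17, EFM18}.
\item The special fiber is $m$-Du Bois: the core of the limit mixed Hodge structure is computed by the $m$-liminal sources \cite{Park25}.
\item General smoothings of secant cubics of Severi varieties and of their hyperplane sections: the limit is computed from an explicit semistable reduction; see \cite{Has00, Laza10, LP26} and the references there.
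\end{itemize}

For $m\ge1$ the method of the first case breaks down, because poles along exceptional divisors need not contribute to the periods. For example, take a constant smooth family and blow up $X_0\times\{0\}\subset\P^n\times C$. The relative form $\Omega/f^{m+1}$ then grows like $t^{-m}$ along the exceptional divisor, although its periods are constant. Our main result says that no such cancellation occurs if the order of the form is measured on $\P^n\times C$ itself, by differential operators.

\smallskip
\noindent
{\bf Definition.} The \emph{Bernstein-Sato polynomial} $b_\X(s)$ of a degeneration is the monic polynomial of least degree for which, near every point of $\P^n\times\{0\}$, there is a differential operator $P$ with regular coefficients such that
$$
b_\X(-\partial_tt)\,f^{-m-1}\equiv t\,P(x,t,\partial_x,t\partial_t)\,f^{-m-1}
$$
modulo functions that are regular for $t\ne0$. Its roots are rational. We denote the greatest root by $-\tau(\X)$ and its multiplicity by $\mu(\X)$.

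\smallskip

Thus $b_\X$ is the least common multiple of polynomials attached to the germs of $\X$ along the special fiber. For a smooth family, $b_\X(s)=s+1$.

\begin{intro-theorem}\label{thm:norm}
For every degeneration $\X$, with $\tau=\tau(\X)$ and $\mu=\mu(\X)$, we have
$$
\|\omega_t\|^2\asymp |t|^{2\tau-2}\,(-\log|t|)^{\mu-1}\qquad\text{as }t\to0 .
$$
\end{intro-theorem}

Here $\asymp$ means that the ratio of the two sides lies between two positive constants. The upper bound is formal, and the content of the theorem is the lower bound. The closest earlier result is the theorem of Davis-L\H{o}rincz-Yang \cite{DLY24} that the minimal exponent gives a pole of the Archimedean zeta function. That theorem concerns integrals against arbitrary test functions, and it uses the positivity of the polarization on the lowest step of a Hodge filtration. Here we integrate one global form, whose leading term need not lie in the lowest step of the Hodge filtration on nearby cycles.

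The same leading term determines the core of the limit mixed Hodge structure $H^{n-1}(\X_\infty,\Q)$. Following Laza and Park \cite{Park25}, the \emph{core} is the unique simple subquotient with $\gr_F^m\neq0$.

\smallskip
\noindent
{\bf Definition.} Let $\Psi:=\psi_t\Q_\X^H[n](-1)$ be the nearby cycle Hodge module, viewed on $\P^n$. The form $\Omega/f^{m+1}$ has a leading term $\bar u\in H^0(\P^n,\omega_{\P^n}\otimes\Psi)$ with respect to the $V$-filtration; see Section \ref{sec:leading}. A \emph{source} of $\X$ is a simple quotient of the smallest mixed Hodge submodule of $\Psi$ containing $\bar u$.

\begin{intro-theorem}\label{thm:core}
Let $\X$ be a degeneration and let $\cS=\IC_Z^H(\mathbb V)$ be any source of $\X$. Then the class of $\bar u$ in $\HH^0(Z,\cS)$ is nonzero, and the smallest $\Q$-Hodge substructure containing it is isomorphic to
$$
\Core\left(H^{n-1}(\X_\infty,\Q)\right)(-\mu),\qquad \mu=\mu(\X).
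$$
The core has weight $n-\mu$.
\end{intro-theorem}

This is the counterpart, for an arbitrary special fiber, of Park's theorem on cores of liminal sources. It also extends his local criterion for maximal degeneration. Recall that $\X$ is \emph{maximal} if the logarithm $N$ of the unipotent part of the monodromy satisfies $N^{n-2m-1}\neq0$.

\begin{intro-corollary}\label{cor:maximal}
Every degeneration satisfies $1\le\mu(\X)\le n-2m$. Moreover:

\noindent
(1) $\X$ is maximal if and only if $\mu(\X)=n-2m$.

\noindent
(2) The point $0\in C$ is at finite Weil-Petersson distance if and only if $\mu(\X)=1$.
\end{intro-corollary}

\smallskip
\noindent
{\bf The minimal exponent as a Lelong number.}
The invariants $\tau$ and $\mu$ depend on the smoothing. For a general smoothing, they are determined by the special fiber. Let $\wt b_X(s)$ be the least common multiple of the local reduced Bernstein-Sato polynomials of a hypersurface $X$. Its greatest root is $-\wt\alpha(X)$, and we write $\wt\mu(X)$ for the multiplicity of that root.

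\begin{intro-theorem}\label{thm:general}
Let $X=\{f_0=0\}\subset\P^n$ be any hypersurface of degree $d$. Let $g$ be a general member of a linear system of forms of degree $d$ with no base point on $\Sing(X)$, and let $\X=\{f_0+tg=0\}$. Then
$$
\tau(\X)=\min\{1,\wt\alpha(X)-m\}.
$$
If $X$ is not $m$-Du Bois, then $\mu(\X)=\wt\mu(X)$, and every source of $\X$ is supported on the locus $\{x\in X:\wt\alpha_x(X)=\wt\alpha(X)\}$.
\end{intro-theorem}

Now let $n\ge1$ and $d\ge3$ be arbitrary, and let $S_d$ be the space of forms of degree $d$ in $n+1$ variables. Choose $e\ge0$ with $d\mid n+1+e$. For $f\in S_d$ defining a smooth hypersurface, put
$$
\varphi(f):=-\log\big\|\omega_{f+z_1^d+\cdots+z_e^d}\big\| .
$$

\begin{intro-theorem}\label{thm:lelong}
The function $\varphi$ extends to a plurisubharmonic function on $S_d$ satisfying $\varphi(f\circ A)=\varphi(f)+\log|\det A|$ for $A\in GL(n+1)$. For every hypersurface $X=\{f=0\}$, its Lelong number is
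$$
\nu(\varphi,f)=\max\left\{0,\ \frac{n+1}{d}-\wt\alpha(X)\right\}.
$$
\end{intro-theorem}

Park's criterion, that $\wt\alpha(X)\ge\frac{n+1}{d}$ implies GIT semistability, follows at once; see Remark \ref{rmk:GIT}. The theorem also describes what happens below this threshold, and so it imposes global restrictions on minimal exponents.

\begin{intro-corollary}\label{cor:defect}
Put $c=\frac{n+1}{d}$ and $r=\dim\P(S_d)$.

\noindent
(1) Let $C$ be a smooth projective curve, and let $h:C\to\P(S_d)$ parametrize hypersurfaces $X_b$ whose general member is smooth. Then
$$
\sum_{b\in C}\max\{0,\ c-\wt\alpha(X_b)\}\le c\cdot\deg h^*\O(1).
$$

\noindent
(2) For every integer $q\ge1$, there are homogeneous polynomials of degree $\lfloor qc\rfloor$ on $S_d$ whose common zero locus $Z_q\subset\P(S_d)$ satisfies
$$
\{X:\wt\alpha(X)\le c-\tfrac rq\}\subset Z_q\subset\{X:\wt\alpha(X)\le c-\tfrac1q\}.
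$$
\end{intro-corollary}

The inequality in (1) is sharp for all $(n,d)$; see Example \ref{ex:sharp}. By (2), for fixed $d$ and $\epsilon>0$, the hypersurfaces with $\wt\alpha\le c-\epsilon$ are separated from all those with $\wt\alpha\ge c$ by equations of degree polynomial in $n$. For comparison, the discriminant has degree $(n+1)(d-1)^n$.

\smallskip
\noindent
{\bf A canonical bundle formula for higher singularities.}
We return to the case $n+1=(m+1)d$. Let $\pi:P\to B$ be a Zariski locally trivial $\P^n$-bundle over a smooth variety. Let $\X\subset P$ be an effective divisor whose general fiber is a smooth hypersurface of degree $d$. Then
$$
K_P+(m+1)\X\sim\pi^*(K_B+L)
$$
for a divisor $L$ on $B$. For $m\ge1$ the pair $(P,(m+1)\X)$ is not log canonical over any point of $B$, so the canonical bundle formula of Kawamata and Ambro \cite{Kaw98, Amb04} does not apply. We show that it holds once log canonical thresholds are replaced by the roots $\tau$.

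Let $\rho:B'\to B$ be a proper birational morphism with $B'$ smooth. For a prime divisor $E\subset B'$, let $\tau_E$ be the invariant $\tau$ of the degeneration over a general curve transversal to $E$. Define
$$
\Delta_{B'}:=\sum_E(1-\tau_E)E-K_{B'/B},\qquad M_{B'}:=\rho^*L-\sum_E(1-\tau_E)E,
$$
so that $K_{B'}+\Delta_{B'}+M_{B'}=\rho^*(K_B+L)$.

\begin{intro-theorem}\label{thm:cbf}
In this setting, the following hold.

\noindent
(1) Suppose that the family is smooth outside a simple normal crossing divisor of $B'$. Then $M_{B'}$ is the Hodge $\Q$-bundle. In particular, it has nonnegative degree on every complete curve, and it is compatible with pullback to higher models.

\noindent
(2) The total space $\X$ is $m$-Du Bois (resp. $m$-rational) if and only if, for every $B'$, all coefficients of $\Delta_{B'}$ are $\le1$ (resp. $<1$).
\end{intro-theorem}

The condition in (2) says that the generalized pair $(B,\Delta+M)$ is lc (resp. klt). Over a projective curve, (1) gives the exact formula $\deg M=\deg L-\sum_b(1-\tau_b)$. For the Griffiths bundle in place of the Hodge bundle, a height inequality in this direction was proved by Park \cite{Park26}.

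We do not prove Park's conjecture on the Baily-Borel compactification. It requires $M$ to be semiample, as is known for $m=0$ by \cite{BFMT25}. Our results identify $M$, and the graded ring that should define the compactification, in terms of local invariants of singularities; see Remark \ref{rmk:ring}.

All of these theorems rest on Proposition \ref{prop:injectivity}, a criterion for top-degree forms with values in a mixed Hodge module on $\P^n$ to be nonzero in cohomology. The criterion passes to subquotients and to nearby cycles. It therefore needs to be checked only for a smooth hypersurface, where it is a count of degrees.

\smallskip
\noindent
{\bf Example: Determinantal hypersurfaces.}
The following hypersurfaces are of Calabi-Yau type and are not $m$-Du Bois. We apply Theorems \ref{thm:norm} and \ref{thm:general} to a general smoothing.

\textit{Case 1.} $X\subset\P^{d^2-1}$ is defined by the generic $d\times d$ determinant. Then $m+1=d$ and $\wt b_X(s)=(s+2)\cdots(s+d-1)$. Hence $\|\omega_t\|^2\asymp|t|^{4-2d}$.

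\textit{Case 2.} $X\subset\P^{d(2d-1)-1}$ is defined by the generic Pfaffian of degree $d$. Then $m+1=2d-1$ and $\wt b_X(s)=(s+3)(s+5)\cdots(s+2d-3)$. Hence $\|\omega_t\|^2\asymp|t|^{8-4d}$.

\textit{Case 3.} $X\subset\P^5$ is defined by the symmetric $3\times3$ determinant. Then $m=1$ and $\wt b_X(s)=s+\frac32$. Hence $\|\omega_t\|^2\asymp|t|^{-1}$.

In each case the limit is at finite distance, and the core has weight $n-1$ and comes from the singular locus. For $d=3$ these are secant cubics of Severi varieties, and the conclusion agrees with the computations recalled in \cite{LP26}.

\section{Preliminaries}

\subsection{Hodge modules and higher singularities}\label{sec:MHM}

We use Saito's mixed Hodge modules \cite{Sai88, Sai90}, and we denote a mixed Hodge module and its underlying left $\D$-module by the same letter. Morphisms are strict for the Hodge filtration $F_\bullet$ and the weight filtration $W_\bullet$. On a smooth variety $Y$, the module $\O_Y$ has weight $\dim Y$, and its Hodge filtration starts in degree $0$. For an effective divisor $X\subset Y$, we have $F_k\O_Y(*X)=0$ for $k<0$ and $F_k\O_Y(*X)\subset\O_Y((k+1)X)$ for $k\ge0$, with equality if $X$ is smooth.

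\begin{thm}[\cite{MP20, JKSY22, MOPW23, CDM24}]\label{thm:higher}
Let $X$ be an effective divisor on a smooth variety $Y$.

\noindent
(1) $X$ is $m$-Du Bois $\iff\wt\alpha(X)\ge m+1\iff\O_Y((m+1)X)\subset F_m\O_Y(*X)$.

\noindent
(2) $X$ is $m$-rational $\iff\wt\alpha(X)>m+1\iff\O_Y((m+1)X)\subset F_mW_{\dim Y+1}\O_Y(*X)$.
\end{thm}

All of these conditions fail if $X$ is not reduced.

Let $B$ be a smooth affine variety with trivial tangent bundle, possibly a point, and let $\pi:P=\P^n\times B\to B$ be the projection. Write $T$ for the relative tangent bundle. For a mixed Hodge module $\N$ on $P$, put
$$
\E_k(\N):=\omega_{P/B}\otimes F_k\N .
$$
The relative de Rham complex of $\N$ is filtered by the subcomplexes
\begin{equation}\label{eq:DR}
F_k\DR_\pi(\N)=\Big[\textstyle\bigwedge^nT\otimes\E_{k-n}(\N)\to\cdots\to T\otimes\E_{k-1}(\N)\to\E_k(\N)\Big],
\end{equation}
placed in degrees $-n,\dots,0$. We write $\HH^i(\N)$ for the hypercohomology of $\DR_\pi(\N)$. It underlies the mixed Hodge module $\mathcal H^i\pi_*\N$ on $B$. By Saito's strictness theorem, $\HH^i(F_k\DR_\pi(\N))$ injects into $\HH^i(\N)$. We call its image $F_k\HH^i(\N)$. This is the Hodge filtration up to a shift; for $B$ a point, $F_k=F^{n-k}$. Finally, $W_w\HH^0(\N)$ is the image of $\HH^0(W_w\N)$. See \cite[Theorem 2.14 and Proposition 2.15]{Sai90}.

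\subsection{The $V$-filtration and nearby cycles}\label{sec:V}

Let $Y$ be smooth, and let $\M$ be a mixed Hodge module on $Y\times C$ on which $t$ acts bijectively. Let $V^0\D$ be the ring generated by the functions, the vector fields on $Y$, and $t\partial_t$. The Kashiwara-Malgrange filtration $(V^\gamma\M)_{\gamma\in\Q}$ is a discrete decreasing filtration by coherent $V^0\D$-modules. It satisfies $tV^\gamma\M=V^{\gamma+1}\M$, and $N:=\partial_tt-\gamma$ is nilpotent on $\gr_V^\gamma\M$. We use the following facts from \cite[Sections 3.2, 3.3, 5.1 and 5.3]{Sai88}.

\begin{itemize}
\item[(V1)] For $\gamma>0$ we have $F_kV^\gamma\M=V^\gamma\M\cap(F_k\M)[t^{-1}]$. In particular, $tF_kV^\gamma\M=F_kV^{\gamma+1}\M$.
\item[(V2)] The module $\psi_t\M=\bigoplus_{0<\gamma\le1}\gr_V^\gamma\M$, with the induced filtration $F$, underlies a mixed Hodge module. Up to a nonzero constant, $N$ is a morphism $\psi_t\M\to\psi_t\M(-1)$. If $\M$ is pure for $t\ne0$, the weight filtration of $\psi_t\M$ is a shift of the monodromy filtration of $N$.
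\item[(V3)] If $Y=\P^n$, then $V^\gamma\HH^0(\M)$ is the image of $\HH^0(\DR_\pi V^\gamma\M)$. This identifies $\gr_V^\gamma\HH^0(\M)$ with $\HH^0(\gr_V^\gamma\M)$, and $\psi_t\HH^0(\M)$ with $\HH^0(\psi_t\M)$ as mixed Hodge structures.
\end{itemize}

We write $L_\bullet$ for the monodromy filtration centered at $0$. For $j\ge1$ it satisfies
\begin{equation}\label{eq:monodromy}
\ker N^j\subset L_{j-1},\qquad L_{-j}\subset\im N^j .
\end{equation}

For a local section $v$ of $\M$, let $b_v$ be the monic polynomial of least degree with $b_v(-\partial_tt)v\in tV^0\D\cdot v$. The next lemma is standard.

\begin{lem}\label{lem:b}
Suppose that $v\in V^\tau\M$ has nonzero class $\bar v\in\gr_V^\tau\M$. Then $-\tau$ is the greatest root of $b_v$, and its multiplicity is the least $\mu$ with $N^\mu\bar v=0$.
\end{lem}

\begin{proof}
Let $U=V^0\D\cdot v$. Since $s=-\partial_tt$ is central in $V^0\D/tV^0\D$, the polynomial $b_v$ is the minimal polynomial of $s$ on $U/tU$. By the Artin-Rees lemma, $U\cap V^\gamma\M\subset tU$ for $\gamma\gg0$, so $V^\bullet$ induces a finite filtration on $U/tU$. Its first quotient is the submodule of $\gr_V^\tau\M$ generated by $\bar v$. There $s$ has minimal polynomial $(s+\tau)^\mu$. On all the other quotients, the eigenvalues of $s$ are less than $-\tau$.
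\end{proof}

The description by $U/tU$ also shows that $b_v$ does not change when $v$ is multiplied by a unit. For the graph of a function, $b_v$ is known up to one factor.

\begin{prop}[{\cite[Proposition 6.12]{MP20}}]\label{prop:MP}
Let $h$ be a nonzero, noninvertible function on a smooth affine variety $Y$, with reduced Bernstein-Sato polynomial $\wt b_h$. Let $v$ be the class of $(h+t)^{-m-1}$ in $\O_Y[t,(h+t)^{-1}]/\O_Y[t]$. Then
$$
\wt b_h(s-m)\ \big|\ b_v(s)\ \big|\ (s+1)\,\wt b_h(s-m).
$$
\end{prop}

\subsection{The Hodge metric}\label{sec:metric}

Let $\mathbb V$ be a polarized variation of $\Z$-Hodge structure on $B\sm D$, where $B$ is smooth and $D$ is a divisor. Assume that the deepest nonzero step of its Hodge filtration is a line bundle, generated by an algebraic section $\omega$. Let $j:B\sm D\to B$ be the inclusion.

\begin{itemize}
\item[(H1)] Let $(B,D)=(C,0)$. Suppose that $\omega\in V^\tau j_*\mathbb V$, and that its class in $\gr_V^\tau$ lies in $L_\ell$ but not in $L_{\ell-1}$. Then $\|\omega\|^2\asymp|t|^{2\tau-2}(-\log|t|)^\ell$. This is Schmid's norm estimate \cite[Theorem 6.6]{Sch73}.
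\end{itemize}

For a prime divisor $E$ over $B$, define $\ord_E\omega\in\Q$ by requiring that $\|\omega\|=|t|^{\ord_E\omega+o(1)}$ on a general curve transversal to $E$. Let $A_B(E)$ be the log discrepancy of $E$. Let $\rho:B'\to B$ be a log resolution of $(B,D)$ that is an isomorphism over $B\sm D$.

\begin{itemize}
\item[(H2)] The \emph{Hodge $\Q$-bundle} on $B'$ is the extension of the Hodge line bundle in which $\omega$ has order $\ord_E\omega$ along each $E$. It is compatible with pullback and has nonnegative degree on complete curves. The Hodge metric extends to a singular metric on it with plurisubharmonic local weights \cite{Kaw81, FF19}.
\item[(H3)] The section $\omega$ lies in the lowest step of the Hodge filtration of $j_*\mathbb V$ (resp. of $\IC_B(\mathbb V)$) if and only if $A_B(E)+\ord_E\omega\ge0$ (resp. $>0$) for every component $E$ of $\rho^{-1}(D)$. Indeed, after tensoring with $\omega_B$, these steps are the direct images of $\omega_{B'}$ tensored with the Deligne extension of the Hodge line with residues in $[-1,0)$ (resp. $(-1,0]$); see \cite[Section 3.b]{Sai90} and \cite{Sai91}.
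\end{itemize}

\section{Forms with values in a Hodge module on projective space}

In this part, $\pi:P=\P^n\times B\to B$ is as in Section \ref{sec:MHM}. We use the exact Koszul complex
$$
0\to K^0\to K^1\to\cdots\to K^{n+1}\to0,\qquad K^q:=\O_P(q)^{\oplus\binom{n+1}{q}},
$$
in which the image of $K^p\to K^{p+1}$ is $\bigwedge^pT$. It gives a left and a right resolution of $\bigwedge^pT$. Both consist of vector bundles, so they remain exact after tensoring with any coherent sheaf.

\subsection{A vanishing theorem}

The following lemma is proved by the argument that Musta\c t\u a-Popa use for Hodge ideals on $\P^n$ \cite[Section 25]{MP19}; see also \cite{Dut18}.

\begin{lem}\label{lem:vanishing}
For every mixed Hodge module $\N$ on $P$, we have $H^i(P,\E_k(\N)(j))=0$ for all $i>0$, $j\ge1$ and $k\in\mathbb Z$.
\end{lem}

\begin{proof}
It suffices to prove the vanishing for $\G_k:=\omega_{P/B}\otimes\gr_k^F\N$. We argue by induction on $k$, starting from $\G_k=0$ for $k\ll0$.

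Let $\mathcal C^\bullet$ be the graded piece of the absolute de Rham complex of $\N$ whose term in degree $-p$ is $\bigwedge^pT_P\otimes\G_{k-p}$. Then $\HH^i(P,\mathcal C^\bullet(j))=0$ for $i>0$. This is the relative form of Saito's vanishing theorem \cite[Section 2.g]{Sai90}. It follows from the absolute form by extending $\N$ over a projective compactification of $B$ and twisting by a sufficiently ample line bundle on that compactification.

Since $T_B$ is trivial, $\bigwedge^pT_P$ is a direct sum of bundles $\bigwedge^qT$. Hence it has a finite left resolution by sums of line bundles $\O_P(a)$ with $a\ge0$. By induction, $\mathcal C^{-p}(j)$ has no higher cohomology for $p\ge1$. So the quotient complex $(\mathcal C^\bullet/\G_k)(j)$ has hypercohomology only in negative degrees. For $i>0$, both outer terms of the exact sequence
$$
\HH^{i-1}\big((\mathcal C^\bullet/\G_k)(j)\big)\to H^i(\G_k(j))\to\HH^i(\mathcal C^\bullet(j))
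$$
therefore vanish.
\end{proof}

By the lemma, the right resolution of $\bigwedge^pT\otimes\E_k(\N)$ is acyclic. Thus
\begin{equation}\label{eq:koszul}
H^q\big(\textstyle\bigwedge^pT\otimes\E_k(\N)\big)=H^q\Big[H^0(K^{p+1}\otimes\E_k(\N))\to H^0(K^{p+2}\otimes\E_k(\N))\to\cdots\Big],
\end{equation}
where the complex starts in degree $0$. Its term in degree $q$ is a sum of copies of $H^0(\E_k(\N)(p+q+1))$.

\subsection{Condition $A_m$ and injectivity}

\begin{defn}
A mixed Hodge module $\N$ on $P$ satisfies \emph{condition $A_m$} if
$$
H^0\big(P,\E_{m-p}(\N)(2p)\big)=0\qquad\text{for all }p\ge1 .
$$
\end{defn}

\begin{ex}\label{ex:smooth}
Let $X\subset\P^n$ be smooth of degree $d$, and let $\N=\O_{\P^n}(*X)$. Then $\E_{m-p}(\N)=\O(-pd)$ for $0\le p\le m$, and $\E_{m-p}(\N)=0$ for $p>m$. Since $d\ge3$, condition $A_m$ holds. It also holds for $\O_{\P^n}(*X)/\O_{\P^n}$, by the next proposition.
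\end{ex}

\begin{prop}\label{prop:injectivity}
Suppose that $\N$ satisfies condition $A_m$. Then:

\noindent
(1) Every subquotient of $\N$ satisfies condition $A_m$.

\noindent
(2) $H^0(\E_{m-1}(\N))=0$ and $F_m\HH^{-1}(\N)=0$.

\noindent
(3) The natural map $H^0(\E_m(\N))\to F_m\HH^0(\N)$ is injective.
\end{prop}

\begin{proof}
By strictness and Lemma \ref{lem:vanishing}, the functor $\N\mapsto H^0(\E_k(\N)(j))$ is exact for $j\ge1$. This proves (1).

Any coherent sheaf $\E$ embeds into $K^1\otimes\E=\E(1)^{\oplus n+1}$. So the vanishing of $H^0(\E_{m-1}(\N)(2))$ implies that of $H^0(\E_{m-1}(\N))$.

Let $\mathcal Q^\bullet$ be the quotient of $F_m\DR_\pi(\N)$ by its last term $\E_m(\N)$. We have an exact sequence
\begin{equation}\label{eq:les}
0\to F_m\HH^{-1}(\N)\to\HH^{-1}(\mathcal Q^\bullet)\to H^0(\E_m(\N))\to F_m\HH^0(\N)\to\HH^0(\mathcal Q^\bullet).
\end{equation}
By \eqref{eq:DR}, the group $\HH^{-1}(\mathcal Q^\bullet)$ is filtered by subquotients of $H^{p-1}(\bigwedge^pT\otimes\E_{m-p}(\N))$ for $p\ge1$. By \eqref{eq:koszul}, each of these is a subquotient of a sum of copies of $H^0(\E_{m-p}(\N)(2p))=0$. Hence $\HH^{-1}(\mathcal Q^\bullet)=0$, which gives (3) and the rest of (2).
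\end{proof}

\section{Hodge theory of arbitrary degenerations}

\subsection{The leading term and the Hodge norm}\label{sec:leading}

Let $\X=\{f=0\}\subset P=\P^n\times C$ be a degeneration. After shrinking $C$, we may assume that it is affine, that $t$ vanishes only at $0$, and that $dt$ vanishes nowhere. Consider the mixed Hodge module
$$
\M:=\O_P(*\X)[t^{-1}]\big/\O_P[t^{-1}].
$$
For $t\ne0$ it is the pure Hodge module $\Q_\X^H[n](-1)$, and $F_k\M$ consists of the classes with a pole of order at most $k+1$. Thus $\Psi=\psi_t\M$. By (V3),
$$
H:=\HH^0(\Psi)=H^{n-1}(\X_\infty,\Q)(-1).
$$
On both $\Psi$ and $H$ we have $L_\ell=W_{n+1+\ell}$. The subspace $F_mH$ is the limit Hodge line, and it is one-dimensional.

\begin{lem}\label{lem:psi}
The mixed Hodge module $\Psi$ satisfies condition $A_m$.
\end{lem}

\begin{proof}
Fix $p\ge1$, and let $\E:=\omega_{P/C}\otimes F_{m-p}V^{>0}\M\otimes\O_P(2p)$. This is a coherent sheaf without $t$-torsion. By (V1), $\E/t\E$ has a finite filtration whose graded pieces add up to $\E_{m-p}(\Psi)(2p)$. By Lemma \ref{lem:vanishing}, these pieces have no higher cohomology. Hence $\E/t\E$ has no higher cohomology, and
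$$
h^0\big(\E_{m-p}(\Psi)(2p)\big)=h^0(\E/t\E).
$$
Since $\E$ is flat over $0\in C$, cohomology and base change shows that this number equals $h^0$ of the restriction of $\E$ to a general fiber. That is zero by Example \ref{ex:smooth}.
\end{proof}

Let $u\in H^0(P,\omega_{P/C}\otimes\M)$ be the class of $\Omega/f^{m+1}$. Up to a nonzero constant, its image in $\HH^0(\M)$ is $\omega_t$. Since $\omega_t\ne0$, (V3) shows that $u$ does not lie in $V^\gamma$ for all $\gamma$. Put $\tau=\tau(\X)$ and $\mu=\mu(\X)$. By Lemma \ref{lem:b}, $u$ lies in $V^\tau$ and not in $V^{>\tau}$.

Choose the integer $a$ with $0<\tau+a\le1$. Since $u$ lies in $F_m$ for $t\ne0$, (V1) shows that $t^au$ lies in $F_mV^{\tau+a}$. The \emph{leading term} of $u$ is the class of $t^au$ in $\gr_V^{\tau+a}$. It is a section
$$
\bar u\in H^0(\P^n,\E_m(\Psi)),\qquad\text{with}\quad N^\mu\bar u=0\quad\text{and}\quad N^{\mu-1}\bar u\ne0,
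$$
where the last two statements follow from Lemma \ref{lem:b}.

\begin{lem}\label{lem:weight}
The section $\bar u$ lies in $L_{\mu-1}\Psi$ and not in $L_{\mu-2}\Psi$.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:monodromy}. Suppose that $\bar u$ lies in $L_{\mu-2}\Psi$. Then $N^{\mu-1}\bar u$ lies in $L_{-\mu}\Psi\subset\im N^\mu$. It also lies in $F_{m+\mu-1}\Psi$. By the strictness of $N^\mu:\Psi\to\Psi(-\mu)$,
$$
F_{m+\mu-1}\Psi\cap\im N^\mu\simeq F_{m-1}(\Psi/\ker N^\mu).
$$
So $N^{\mu-1}\bar u$ defines a nonzero global section of $\E_{m-1}(\Psi/\ker N^\mu)$. This contradicts Lemma \ref{lem:psi} and Proposition \ref{prop:injectivity}(1),(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
By (V3), the section $t^a\omega_t$ lies in $V^{\tau+a}\HH^0(\M)$, and its class in $\gr_V^{\tau+a}$ is a nonzero multiple of the cohomology class $[\bar u]\in H$. By Lemma \ref{lem:weight}, $[\bar u]\in L_{\mu-1}H$.

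The image of $\bar u$ in $H^0(\E_m(\Psi/L_{\mu-2}\Psi))$ is nonzero, again by Lemma \ref{lem:weight}. The quotient $\Psi/L_{\mu-2}\Psi$ satisfies condition $A_m$. So Proposition \ref{prop:injectivity}(3) shows that $[\bar u]$ has nonzero image in $\HH^0(\Psi/L_{\mu-2}\Psi)$. Since $L_{\mu-2}H$ is the image of $\HH^0(L_{\mu-2}\Psi)$, we conclude that
\begin{equation}\label{eq:exact weight}
[\bar u]\in L_{\mu-1}H\sm L_{\mu-2}H .
\end{equation}
The theorem now follows from (H1).
\end{proof}

\subsection{Sources and cores}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Let $\N\subset\Psi$ be the smallest mixed Hodge submodule containing $\bar u$. It exists because $\Psi$ has finite length. By strictness, $\bar u\in H^0(\E_m(\N))$. By Proposition \ref{prop:injectivity}(2), $F_m\HH^{-1}(\Psi/\N)=0$, so the map $F_m\HH^0(\N)\to F_mH$ is injective. The target is a line, and it is spanned by $[\bar u]$ by \eqref{eq:exact weight}. Hence $F_m\HH^0(\N)$ is also the line spanned by the class of $\bar u$.

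It follows that $\HH^0(\N)$ has exactly one composition factor $A$ with $F_mA\neq0$. If a morphism of mixed Hodge structures out of $\HH^0(\N)$ does not kill the class of $\bar u$, then $A$ is also the only composition factor of its image with $F_m\ne0$. We apply this to two morphisms.

First, let $\N\to\cS$ be a source. The image of $\bar u$ in $\cS$ is nonzero, by the minimality of $\N$. By Proposition \ref{prop:injectivity}(3), its class in $\HH^0(\cS)$ is nonzero. Now $\HH^0(\cS)$ is pure and polarizable, so the image of $\HH^0(\N)$ in it is semisimple. The class of $\bar u$ therefore lies in a simple summand isomorphic to $A$. This summand is the smallest Hodge substructure containing the class.

Second, consider $\HH^0(\N)\to H$. By \eqref{eq:exact weight}, $A$ is a summand of $\gr^L_{\mu-1}H$, and so it has weight $n+\mu$. It contains a class of type $(n-m,m+\mu)$, hence also one of type $(m+\mu,n-m)$. Applying the isomorphism $N^{\mu-1}:\gr^L_{\mu-1}H\to(\gr^L_{1-\mu}H)(1-\mu)$, we find that $A(\mu)$ is a simple subquotient of $H(1)=H^{n-1}(\X_\infty,\Q)$. It has weight $n-\mu$ and contains a class of type $(m,n-m-\mu)$. Therefore $A(\mu)$ is the core.
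\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:maximal}]
Every Hodge type $(p,q)$ of $H^{n-1}(\X_\infty,\Q)$ has $p,q\ge m$. The core has weight $n-\mu$, so $\mu\le n-2m$. The degeneration is maximal if and only if $W_{2m}H^{n-1}(\X_\infty,\Q)\ne0$. This subspace has type $(m,m)$, and $\gr_F^m$ is one-dimensional. So it is nonzero if and only if the core has weight $2m$, which proves (1).

By Wang's criterion \cite[Theorem 1.1]{Wang97}, the point $0$ is at finite distance if and only if $N$ kills the limit Hodge line. By \eqref{eq:exact weight}, $N^{\mu-1}[\bar u]\ne0$, while $N^\mu[\bar u]=0$. This proves (2).
\end{proof}

\subsection{General smoothings}

Where $g\ne0$, the family $f_0+tg=0$ is the graph of a function, and Proposition \ref{prop:MP} applies. The point of the next lemma is that nothing worse happens along $g=0$.

\begin{lem}\label{lem:general}
In the setting of Theorem \ref{thm:general}, fix an open subset $U\subset\P^n$. Put $\beta(s):=(s+1)\wt b_{X\cap U}(s-m)$, and let $-\gamma$ be its greatest root. For general $g$, the Bernstein-Sato polynomial of $\X$ along $U\times\{0\}$ has no root greater than $-\gamma$, and the multiplicity of $-\gamma$ in it is at most its multiplicity in $\beta$.
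\end{lem}

\begin{proof}
At a point outside $X$ the local polynomial is $1$. At a smooth point of $X$, the functions $f$ and $t$ are part of a coordinate system, and the local polynomial is $s+1$. We can cover $\Sing(X)\cap U$ by finitely many affine open sets, on each of which some member of the linear system is invertible. So we may assume that $U$ is affine and that the system has a basis $g_0,\dots,g_l$ with $g_0$ invertible on $U$. Write
$$
g=\sum a_ig_i,\qquad h=f_0/g_0,\qquad z=g/g_0=a_0+\sum_{i\ge1}a_ig_i/g_0 .
$$
Let $v$ be the class of $(h+tz)^{-m-1}$. It agrees with the class of $f^{-m-1}$ up to a unit.

Regard the $a_i$ as indeterminates, and work over the algebraic closure $K$ of $\C(a_0,\dots,a_l)$. Since $K\simeq\C$ as a field, Section \ref{sec:V} applies over $K$. The derivation $\partial:=\partial/\partial a_0$ extends to $K$ and acts on $\M$, commuting with $\partial_tt$.

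\smallskip
\noindent
\textit{Claim.} The operator $\partial$ preserves the $V$-filtration.

Let $w\in V^\lambda\M$, and write $b_w(-\partial_tt)w=tQw$ with $Q\in V^0\D$. Since $b_w$ has rational coefficients, applying $\partial$ gives
$$
b_w(-\partial_tt)\,\partial w=tQ\,\partial w+t[\partial,Q]w,\qquad[\partial,Q]\in V^0\D .
$$
Suppose that $\partial w$ lies in $V^{\lambda'}\M$ and has nonzero class in $\gr_V^{\lambda'}\M$, with $\lambda'<\lambda$. The right side lies in $V^{\lambda'+1}\M$, so $-\lambda'$ is a root of $b_w$. This contradicts Lemma \ref{lem:b}, and the claim follows.

\smallskip

By Proposition \ref{prop:MP}, there is an equation
$$
\beta(-\partial_tt)(h+t)^{-m-1}\equiv t\,P(x,t,\partial_x,t\partial_t)(h+t)^{-m-1},
$$
with $P$ polynomial in $t$. Substitute $tz$ for $t$, treating $z$ as an independent variable. This does not change $t\partial_t$. Then pass from the coordinates $(x,z,a_1,\dots,a_l)$ to $(x,a_0,\dots,a_l)$. A vector field $\xi$ on $U$ becomes $\xi-\xi(z)\partial$. We obtain
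$$
\beta(-\partial_tt)v=tP'v,
$$
with $P'$ in the ring generated by $V^0\D$ and $\partial$.

Suppose that $v\in V^{\tau'}\M$ has nonzero class $\bar v\in\gr_V^{\tau'}\M$. By the claim, $tP'v\in V^{\tau'+1}\M$, so $\beta(-\partial_tt)\bar v=0$. By Lemma \ref{lem:b}, the greatest root of $b_v$ over $K$ is therefore a root of $\beta$, and its multiplicity in $b_v$ is at most its multiplicity in $\beta$. Finally, the functional equation for $b_v$ over $K$ specializes to general values of the $a_i$. So the polynomial for a general $g$ divides $b_v$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The general fiber of $\X$ is smooth, by Bertini's theorem and the smoothness of $X$ along the base locus.

If $\wt\alpha(X)\ge m+1$, then Lemma \ref{lem:general} gives $\tau(\X)\ge1$. In this case $X$ is reduced. It has a smooth point, so $-1$ is a root of $b_\X$ and $\tau(\X)=1$.

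Suppose that $\wt\alpha(X)<m+1$, and put $\gamma=\wt\alpha(X)-m<1$. By Lemma \ref{lem:general}, $b_\X$ has no root greater than $-\gamma$, and the multiplicity of $-\gamma$ is at most $\wt\mu(X)$. Choose a point $x$ at which $-\wt\alpha(X)$ is a root of multiplicity $\wt\mu(X)$ of the local reduced Bernstein-Sato polynomial. A general $g$ does not vanish at $x$, so $f$ is a unit times $f_0/g+t$ near $x$. By Proposition \ref{prop:MP}, $(s+\gamma)^{\wt\mu(X)}$ divides $b_\X$. Hence $\tau(\X)=\gamma$ and $\mu(\X)=\wt\mu(X)$.

Let $\Sigma$ be the closed set where $\wt\alpha_x(X)=\wt\alpha(X)$. By Lemma \ref{lem:general} for $U=\P^n\sm\Sigma$, the section $\bar u$ vanishes on $U$. It therefore lies in the mixed Hodge submodule of $\Psi$ formed by the sections supported on $\Sigma$. So every source is supported on $\Sigma$.
\end{proof}

\section{The Hodge bundle over bases of any dimension}

\subsection{Lelong numbers}

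In this subsection, $n\ge1$ and $d\ge3$ are arbitrary, $c=\frac{n+1}{d}$, and $n+1+e=(m+1)d$.

\begin{proof}[Proof of Theorem \ref{thm:lelong}]
Let $X=\{f=0\}$, and let $X'=\{f+z_1^d+\cdots+z_e^d=0\}\subset\P^{n+e}$. The singular locus of $X'$ is $\Sing(X)\times\{z=0\}$. Hence the linear system $S_d$ has no base point on it. By the Thom-Sebastiani theorem \cite{Sai94}, $\wt\alpha(X')=\wt\alpha(X)+\frac ed$, so $m+1-\wt\alpha(X')=c-\wt\alpha(X)$. For general $g\in S_d$, Theorems \ref{thm:norm} and \ref{thm:general} give
\begin{equation}\label{eq:slope}
\lim_{t\to0}\frac{\varphi(f+tg)}{\log|t|}=\max\{0,\ c-\wt\alpha(X)\}.
\end{equation}

In particular, the generator of the Hodge line has order $\le0$ along the discriminant. By (H2), $\varphi$ extends as a plurisubharmonic function across the smooth points of the discriminant. The remaining set has codimension at least $2$, so $\varphi$ extends to $S_d$.

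The Lelong number of a plurisubharmonic function at a point equals that of its restriction to almost every line through the point \cite{Siu74}. So \eqref{eq:slope} computes $\nu(\varphi,f)$. The transformation rule follows from $A^*\Omega=\det(A)\,\Omega$ off the discriminant, and then holds everywhere by the uniqueness of the extension.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:defect}]
Taking $A$ scalar gives $\varphi(\lambda f)=\varphi(f)+c\log|\lambda|$. So $\varphi$ is the weight of a semipositive singular metric on the $\Q$-line bundle $\O(c)$ over $\P(S_d)=\P^r$.

In (1), the curvature of its pullback to $C$ is a positive measure of total mass $c\cdot\deg h^*\O(1)$. Lelong numbers do not decrease under pullback, so the mass at $b$ is at least $\max\{0,c-\wt\alpha(X_b)\}$. This proves (1).

For (2), let $\mathcal J$ be the multiplier ideal of $q\varphi$ on $\P^r$, and let $Z_q$ be its zero locus. We use the theorems of Skoda and Nadel; see \cite[Chapter 5]{Dem12}. By Skoda's lemma, $Z_q$ contains the points where $q\nu\ge r$ and is contained in the set where $q\nu\ge1$. This gives the two inclusions. By Nadel vanishing, $H^i(\mathcal J(j))=0$ for $i>0$ and $j+r+1>qc$. Hence $\mathcal J$ is $\lfloor qc\rfloor$-regular, and $\mathcal J(\lfloor qc\rfloor)$ is globally generated.
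\end{proof}

\begin{ex}\label{ex:sharp}
Let $f_1$ and $f_2$ be Fermat forms of degree $d$ in disjoint sets of $n_1\ge1$ and $n_2\ge1$ variables, where $n_1+n_2=n+1$. The pencil that they span has two singular members, with minimal exponents $\frac{n_1}{d}$ and $\frac{n_2}{d}$. The left side of Corollary \ref{cor:defect}(1) is $\frac{n_2}{d}+\frac{n_1}{d}=c$, so equality holds.
\end{ex}

\begin{rmk}\label{rmk:GIT}
Suppose that $X=\{f=0\}$ is GIT unstable. Choose a one-parameter subgroup $A(t)$ of $SL(n+1)$ with $f\circ A(t)\to0$. For general $g$ and $l\gg0$, the form $t^{-1}(f+t^lg)\circ A(t)$ stays bounded as $t\to0$. Since $\varphi$ is locally bounded above, this gives $\varphi(f+t^lg)\le c\log|t|+O(1)$. By \eqref{eq:slope}, $\wt\alpha(X)<c$. This recovers the semistability criterion of \cite{Park25}.
\end{rmk}

\subsection{The canonical bundle formula and inversion of adjunction}

We again assume that $n+1=(m+1)d$. For the universal hypersurface, whose total space is smooth, the description of the Hodge filtration by residues in Step 1 below goes back to Schnell \cite{Sch12}.

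\begin{proof}[Proof of Theorem \ref{thm:cbf}]
The line bundle $\O_B(L)=\pi_*\omega_{P/B}((m+1)\X)$ is locally generated by $u=\Omega/f^{m+1}$. Over the smooth locus, the residue identifies it with the Hodge line bundle, and sends $u$ to $\omega=\omega_f$. By Theorem \ref{thm:norm},
\begin{equation}\label{eq:order}
\ord_E\omega=\tau_E-1
\end{equation}
for every prime divisor $E$ over $B$. In particular, $\tau_E$ does not depend on the general transversal curve. Statement (1) now follows from (H2).

By \eqref{eq:order}, the coefficient of $E$ in $\Delta_{B'}$ is $1-(A_B(E)+\ord_E\omega)$. Statement (2) is local on $B$, so we may assume that $P=\P^n\times B$ is as in Section \ref{sec:MHM}. Let $D\subset B$ be any reduced divisor outside which the fibers are smooth hypersurfaces, and put
$$
\N:=\O_P(*(\X+\pi^*D)).
$$
Then $\HH^0(\N)=j_*\mathbb V$, where $\mathbb V$ is the variation of weight $n+1$ on $B\sm D$ with fibers $H^n(\P^n\sm X_b)\simeq H^{n-1}_{\rm prim}(X_b)(-1)$. The lowest step of its Hodge filtration is $F_m\HH^0(\N)$. With $w:=\dim P+1$, we have $W_w\HH^0(\N)=\IC_B(\mathbb V)$.

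\smallskip
\noindent
\textit{Step 1.} $\N$ satisfies condition $A_m$, and the map $H^0(\E_m(\N))\to F_m\HH^0(\N)$ is bijective.

Each $H^0(\E_k(\N)(j))$ is a torsion-free $\O(B)$-module, since its elements are rational forms. So condition $A_m$ follows from Example \ref{ex:smooth}. The map is then injective by Proposition \ref{prop:injectivity}.

By \eqref{eq:les}, surjectivity follows if $H^p(\bigwedge^pT\otimes\E_{m-p}(\N))=0$ for $1\le p\le m$. In the complex \eqref{eq:koszul} that computes this group, the term of degree $p-1$ vanishes by condition $A_m$. So the group is a submodule of the term of degree $p$, and it is torsion-free. Over $B\sm D$ it equals
$$
H^p\big(\P^n,\Omega_{\P^n}^{n-p}((m+1-p)d)\big)\otimes\O_{B\sm D},
$$
which is zero by Bott vanishing. Hence the group is zero.

\smallskip
\noindent
\textit{Step 2.} $\X$ is $m$-Du Bois if and only if $\omega\in F_m\HH^0(\N)$.

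The inclusion $\O_P(*\X)\subset\N$ is strict for both filtrations. By Theorem \ref{thm:higher}(1), $\X$ is therefore $m$-Du Bois if and only if $u\in H^0(\E_m(\N))$. If this holds, then $\omega\in F_m\HH^0(\N)$. Conversely, if $\omega\in F_m\HH^0(\N)$, then by Step 1 it is the class of some $u'\in H^0(\E_m(\N))$. Over $B\sm D$ the sheaf $\E_m(\N)$ is freely generated by $u$, so $u'=hu$ for a function $h$ on $B\sm D$. Comparing classes gives $h=1$, and so $u=u'$.

\smallskip
\noindent
\textit{Step 3.} $\X$ is $m$-rational if and only if $\omega\in F_mW_w\HH^0(\N)$.

By Step 2, either condition implies that $u\in H^0(\E_m(\N))$, so we assume this. By Theorem \ref{thm:higher}(2), $\X$ is $m$-rational if and only if $u$ has image zero in $H^0(\E_m(\N/W_w\N))$. The quotient $\N/W_w\N$ satisfies condition $A_m$. By Proposition \ref{prop:injectivity}(3), the image of $u$ vanishes if and only if $\omega$ has image zero in $\HH^0(\N/W_w\N)$. This says that $\omega\in W_w\HH^0(\N)$.

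\smallskip

By (H3), $\X$ is thus $m$-Du Bois (resp. $m$-rational) if and only if $A_B(E)+\ord_E\omega\ge0$ (resp. $>0$) for every boundary divisor $E$ of a log resolution of $(B,D)$. This holds for every choice of $D$ and of the resolution. Every prime divisor over $B$ is such a boundary divisor for some choice, so (2) follows.
\end{proof}

\begin{rmk}\label{rmk:ring}
Let $R_q$ be the space of $SL(n+1)$-invariant polynomials $\Theta$ of degree $q(m+1)$ on $S_d$ such that
$$
\ord_t\,\Theta(f_t)\ge q\,(1-\tau(\X))\qquad\text{for every degeneration }\X=\{f=0\}.
$$
By Theorem \ref{thm:norm}, the map $\Theta\mapsto\Theta(f)\,\omega_f^{\otimes q}$ identifies $R_q$ with the space of sections of moderate growth of the $q$-th power of the Hodge bundle. If Park's compactification exists, it is therefore $\mathrm{Proj}\bigoplus_qR_q$, and the definition of this ring involves no periods. Whether the ring is finitely generated for all $(n,d)$ remains open.
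\end{rmk}

\end{document}
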